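\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\Cu}{C_{\mathsf{u}}}
\newcommand{\Cc}{C_{\mathsf{c}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the Existence of Disordered Stealthy Point Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
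In this paper we prove that disordered stealthy point processes exist in every dimension $d\geq 2$. We construct a random Delone set which is isotropic and mixing of all orders, and whose structure factor is smooth and vanishes on a ball around the origin. Its correlations decay at any prescribed rate allowed by the uncertainty principle. We also show that every free probability preserving action of $\RR^d$ is isomorphic to a stealthy Delone process. Both results come from a method which prescribes the Fourier transform of a Delone set on a ball, subject only to an admissibility condition.
\end{abstract}

\maketitle

\section{Introduction}

The diffraction of a stationary point process near the origin describes its density fluctuations on large scales. When the structure factor tends to zero at the origin the process is called hyperuniform \cite{Tor}. The extreme case is that of a \textbf{stealthy} process, for which the structure factor vanishes on a whole ball. Such a process does not scatter long waves at all.

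Crystals are stealthy. Numerical work of Torquato, Stillinger and their collaborators indicates that there are also stealthy configurations which are isotropic and have no Bragg peaks \cite{UST,TZS}, and these are used in the design of photonic materials \cite{FTS}. Ghosh and Lebowitz proved that stealthy processes are very constrained: their holes have bounded size, and the configuration outside a bounded set determines the configuration inside \cite{GL}. See \cite{LR} for further results of this kind.

The existence of disordered examples in infinite volume has been the open problem behind this theory (compare \cite{GL,LR}). The stealthy point sets known to us are built from lattices, from Fourier quasicrystals \cite{KS,AKKV}, or from perturbed lattices \cite{KL}, and they have non-trivial Bragg peaks. On the line this cannot be avoided \cite{AGL}. In higher dimensions the question is whether a stealthy point process can be mixing, and whether it can also be isotropic and have rapidly decaying correlations.

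The closest earlier results reach either a zero of finite order, or a true gap together with long range order. Tilings by cells of equal volume were used in \cite{GJT} to produce hyperuniform sets. Lotz and Klatt \cite{LK} construct isotropic processes whose structure factor vanishes at the origin to any given finite order. Bj\"orklund \cite{Bj1,Bj2} realizes free ergodic actions by Delone processes which are hyperuniform to any finite order when $d\ge2$, and by stealthy ones when the action is induced from a lattice, and so has non-trivial eigenvalues. These three preprints are quoted from memory, and no proof below depends on them.

We answer the question in Theorem~\ref{thm:main}. For each $d\geq2$ there is a stealthy Delone process which is invariant under all isometries and mixing of all orders. Its structure factor is smooth, and its correlations can be made to decay like $\exp(-t/\log^2t)$. More generally, they can be made to decay like $e^{-\omega(t)}$ for any concave $\omega$ with $\int_1^\infty\omega(t)t^{-2}dt<\infty$, and this condition is sharp. In Theorem~\ref{thm:actions} we show that for $d\geq2$ stealthiness puts no restriction on the dynamics: every free probability preserving action of $\RR^d$ is isomorphic to a stealthy Delone process. The same theorem lets us prescribe the diffraction on the ball, instead of making it vanish.

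Our method bears a resemblance to the approach of Strungaru \cite{Str} to Fourier transformability. There, the convolutions of a weakly admissible measure with band-limited functions are shown to be bounded and uniformly continuous. An identity between Fourier transforms is then proved as an identity between such functions, and the outcome is that a necessary admissibility condition is also sufficient. In our setting the positions of the atoms are the unknown. The condition that $\widehat{\delta_\Lambda}$ has given values on a ball becomes a nonlinear equation in a space of bounded functions, which we solve by contraction. Once more admissibility is the only obstruction (Theorem~\ref{thm:char}). The solution is unique, so it inherits the symmetries of the data, and it depends very weakly on distant data.

Several ideas are borrowed. Creating a spectral gap by a fixed point argument goes back to Kargaev \cite{Kar}, and Kolountzakis and Lev applied it to perturbations of $\ZZ$ \cite{KL}. Moving the points of an equal volume partition to an exact quadrature is the strategy of \cite{BRV} for spherical designs. Bounded flows are used to compare point sets with Lebesgue measure in \cite{Lac,MU}. To remove the underlying lattice we work with flows modulo one, and for $d\geq2$ a uniformly random such flow has finite range of dependence.

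The radius $R$ of the gap and the density $\rho$ of our processes satisfy $\rho\geq CR^d$. This is the optimal order, but our constant is large. We do not reach the whole range of gaps seen numerically, and we make no claim about the particular ensembles sampled in \cite{UST,TZS}.

\section{Definitions and notations}

We write $\ee(t)=e^{2\pi it}$, $\TT=\RR/\ZZ$ and $\widehat f(k)=\int f(x)\ee(-k\cdot x)\,dx$. The open ball with centre $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. Fourier transforms and divergences of measures are taken in the sense of distributions. For a scalar or vector valued measure $\nu$ on $\RR^d$ we set
\[
\|\nu\|:=\sup_{x\in\RR^d}|\nu|(B(x,1)) \,,
\]
and $\nu$ is \textbf{translation bounded} if $\|\nu\|<\infty$. A bounded function $u$ is identified with the measure $u\,dx$.

A set is \textbf{$r$-separated} if its distinct points are at distance at least $r$. A set $\Lambda$ is a \textbf{Delone set} if it is $r$-separated and meets every ball of radius $r'$, for some $r,r'>0$. Its Dirac comb is $\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$.

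\subsection{Point Processes}

A \textbf{Delone process} is a random Delone set, with non-random constants $r,r'$, whose law is translation invariant. Its \textbf{density} $\rho$ and its \textbf{Bartlett spectrum} $\sigma$ are defined by
\[
\EE\,\delta_\Lambda(f)=\rho\int f\,dx \,,\qquad \Var\delta_\Lambda(f)=\int|\widehat f|^2\,d\sigma
\]
for Schwartz functions $f$. For an ergodic process, $\rho^2\delta_0+\sigma$ is almost surely the diffraction measure of $\Lambda$ (see \cite{TAO}). Where $\sigma=\rho\,S(k)\,dk$, the function $S$ is called the \textbf{structure factor}.

\begin{definition}
The process is \textbf{stealthy}, with gap $B_R$, if $\sigma(B_R)=0$. Equivalently, almost surely $\widehat{\delta_\Lambda}=\rho\,\delta_0$ on $B_R$.
\end{definition}

A \textbf{local polynomial} is a polynomial in finitely many of the variables $\delta_\Lambda(f)$, with $f$ Lipschitz and compactly supported. For a Delone process these form an algebra of bounded random variables which generates the $\sigma$-algebra, and so they are dense in $L^2$. The process is \textbf{mixing of all orders} if, for all bounded measurable $F_1,\dots,F_n$,
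\begin{equation}\label{eq:defect}
\EE\prod_{i=1}^nF_i(\Lambda-x_i)-\prod_{i=1}^n\EE F_i(\Lambda)
\end{equation}
tends to $0$ as $\min_{i\neq j}|x_i-x_j|\to\infty$.

\subsection{Weights}

\begin{definition}
A \textbf{weight} is an increasing concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$, $\omega(t)/\log t\to\infty$ and
\begin{equation}\label{eq:logint}
\int_1^\infty\frac{\omega(t)}{t^2}\,dt<\infty \,.
\end{equation}
\end{definition}

Examples are $\sqrt t$ and $t/\log^2(e^3+t)$. A weight is subadditive, and $\omega(t)/t$ decreases to $0$.

Up to the end of Section~\ref{sec:prescribed} a weight $\omega$ is fixed. Unless stated otherwise, $C$ denotes constants which depend only on $d$ and $\omega$. In statements which do not mention a weight we take $\omega(t)=\sqrt t$.

\section{Weakly Admissible Measures and Band-limited Kernels}

In this section we recall a result of \cite{Str}, and we prove the related quantitative estimates that we need.

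A measure $\nu$ is \textbf{weakly admissible} if $\widehat f\in L^2(|\nu|)$ for all $f\in\Cc(\RR^d)$.

\begin{theorem}\cite[Thm.~3.3, Thm.~4.3]{Str}\label{thm:Str}
A measure $\nu$ on $\RR^d$ is weakly admissible if and only if it is translation bounded. In this case $|\widehat f|^2*\nu$ is bounded and uniformly continuous for all $f\in\Cc(\RR^d)$.
\end{theorem}

We will use one band-limited kernel, chosen to decay almost exponentially. Set $\Psi(x):=e^{-3\omega(|x|)}$. By subadditivity, $\Psi(x+z)\leq C\Psi(x)$ for $|z|\le1$.

\begin{lemma}\label{lem:kernel}
There is a real radial Schwartz function $\psi$ such that $\widehat\psi$ has compact support, $\widehat\psi=1$ on $B_1$, and $|\partial^\alpha\psi|\leq C\Psi$ for $|\alpha|\leq2$.
\end{lemma}
\begin{proof}
Ingham's theorem \cite{Ing} says that if $\theta$ decreases to $0$ and $\int_1^\infty\theta(t)t^{-1}dt<\infty$, then every interval supports a non-zero continuous function whose Fourier transform is $O(e^{-|t|\theta(|t|)})$. We apply it with $\theta(t)=3\omega(t)/t$. After a modulation and a normalisation, the function has integral $1$.

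Take the product of $d$ copies, average over the orthogonal group, and take the real part. This gives a real radial $\eta$ supported in $B_{1/3}$, with $\int\eta=1$ and $|\widehat\eta|\leq C\Psi$. Define $\psi$ by $\widehat\psi=1_{B_2}*\eta*\eta*\eta$. Then $\widehat\psi=1$ on $B_1$ and $\psi=\widehat{1_{B_2}}\,\widehat\eta^{\,3}$. All derivatives of the factors are bounded, and for $|\alpha|\le 2$ each term of $\partial^\alpha\psi$ keeps an undifferentiated factor $\widehat\eta$.
\end{proof}

The next lemma contains the uniform bound, and the way in which an identity between bounded functions yields one between Fourier transforms.

\begin{lemma}\label{lem:admis}
Let $\nu$ be a weakly admissible scalar or vector valued measure. Then
\begin{itemize}
\item[(i)] For all $x,z\in\RR^d$ we have
\[
\int\Psi(x-y)\,e^{\omega(|y-z|)}\,d|\nu|(y)\leq C\|\nu\|\,e^{\omega(|x-z|)} \,.
\]
In particular, taking $z=x$, we have $\Psi*|\nu|\leq C\|\nu\|$.
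\item[(ii)] If a bounded function $U$ satisfies $U=\psi*(\nu+U)$, then $\widehat\nu=0$ on $B_1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By subadditivity the integrand is at most $e^{\omega(|x-z|)}e^{-2\omega(|x-y|)}$. The last factor decays faster than any power, so we can sum over a covering by unit balls.

(ii) We have $\widehat U=\widehat\psi\,(\widehat\nu+\widehat U)$, and $\widehat\psi=1$ on $B_1$.
\end{proof}

\section{Correcting the Fourier Transform on a Ball}

In this section we show that a positive measure which is close to a given density can be deformed so that the two have exactly the same Fourier transform on $B_1$. The deformation can be switched off on a small set by a cutoff $\chi$.

\begin{definition}
An \textbf{$\varepsilon$-datum} is a tuple $(\mu,u,w,\chi)$, where $\mu$ is a positive measure, $u$ is a bounded real function, $w$ is an $\RR^d$-valued measure and $\chi:\RR^d\to[0,1]$ is of class $C^1$, such that
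\begin{equation}\label{eq:datum}
\mu=(1+u)\,dx+\dv w
\end{equation}
and
\[
\|u\|_\infty+\|(1-\chi)\,dx\|+(1+\|\nabla\chi\|_\infty)\,\|w\|\leq\varepsilon \,.
\]
\end{definition}

For a $C^1$ vector field $U$ we write $|U|_1(x):=|U(x)|+|\nabla U(x)|$.

\begin{theorem}\label{thm:correction}
There is $\varepsilon_0>0$, depending only on $d$ and $\omega$, and a measurable rule which assigns to each $\varepsilon_0$-datum a $C^1$ vector field $U$, such that the map $\Theta:=\id+\chi U$ has the following properties.
\begin{itemize}
\item[(i)] $\|\chi U\|_\infty\leq1$ and $\|\nabla(\chi U)\|_\infty\leq\frac1{10}$.
\item[(ii)] The Fourier transform of $\Theta_*\mu$ equals $\delta_0+\widehat u$ on $B_1$.
\item[(iii)] The rule commutes with the isometries of $\RR^d$.
\item[(iv)] If two $\varepsilon_0$-data agree on $B(z,r)$, then their vector fields satisfy
\[
|U-U'|_1(x)\leq C\,e^{\omega(|x-z|)-\omega(r)}\qquad\text{for all }x \,.
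\]
\end{itemize}
\end{theorem}
\begin{proof}
We take $\varepsilon_0\le1$. Testing \eqref{eq:datum} against translates of a bump function, and using $\mu\geq0$, gives $\|\mu\|\leq C$.

Let $\mathcal E$ be the Banach space of $C^1$ vector fields with norm $\|U\|_{\mathcal E}=\sup|U|_1<\infty$. For $\|U\|_{\mathcal E}\leq1$ define the translation bounded vector measure
\[
J_U:=\int_0^1(\id+t\chi U)_*(\chi U\mu)\,dt \,.
\]
For a test function $f$, the fundamental theorem of calculus gives
\[
\int\bigl(f(y+\chi U(y))-f(y)\bigr)\,d\mu(y)=\int\nabla f\cdot dJ_U \,.
\]
Therefore
\begin{equation}\label{eq:push}
(\id+\chi U)_*\mu-(1+u)\,dx=\dv(w-J_U) \,.
\end{equation}
We look for a fixed point of
\[
\Phi(U):=\psi*(w-J_U+U) \,.
\]
By Lemma~\ref{lem:admis}(ii) and \eqref{eq:push}, any fixed point satisfies (ii).

Write $\Phi(U)=\psi*w+LU-Q(U)$, where $LU:=\psi*(U-\chi U\mu)$ and
\[
Q(U)(x):=\int G\bigl(x-y,\chi(y)U(y)\bigr)\,d\mu(y) \,,\quad
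G(z,v):=v\int_0^1\bigl(\psi(z-tv)-\psi(z)\bigr)\,dt \,.
\]
Lemma~\ref{lem:admis}(i) gives $\|\psi*w\|_{\mathcal E}\leq C_1\|w\|$ for a constant $C_1$. Set $\delta:=2C_1\varepsilon_0$, and take $\varepsilon_0$ so small that $\delta\leq\frac1{10}$.

By cutting off and mollifying, \eqref{eq:datum} can be tested against $C^1$ functions which, together with their gradients, are $O(\Psi(x-\cdot))$. Hence the $i$-th component of $LU(x)$ is
\[
\int\psi(x-y)\,(1-\chi-\chi u)(y)\,U_i(y)\,dy+\int\nabla_y\bigl[\psi(x-y)\chi(y)U_i(y)\bigr]\cdot dw(y) \,.
\]
The same formula holds for the first derivatives in $x$, with $\psi$ replaced by its derivatives. It follows that
\[
|LU|_1(x)\leq C\int\Psi(x-y)\,|U|_1(y)\,d\kappa(y) \,,
\]
where
\[
\kappa:=(1-\chi+|u|)\,dx+(1+|\nabla\chi|)\,|w| \,,\qquad \|\kappa\|\leq C\varepsilon_0 \,.
\]
Next, for $|v|,|v'|\leq\delta$ the bounds of Lemma~\ref{lem:kernel} give
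\[
|G(z,v)-G(z,v')|+|\nabla_zG(z,v)-\nabla_zG(z,v')|\leq C\delta\,\Psi(z)\,|v-v'| \,.
\]
Thus, for $\|U\|_{\mathcal E},\|U'\|_{\mathcal E}\leq\delta$,
\begin{equation}\label{eq:contr}
|\Phi(U)-\Phi(U')|_1(x)\leq C\int\Psi(x-y)\,|U-U'|_1(y)\,d(\kappa+\delta\mu)(y) \,.
\end{equation}
Here $\|\kappa+\delta\mu\|\leq C\varepsilon_0$. By Lemma~\ref{lem:admis}(i) we can fix $\varepsilon_0$ so that, on the closed ball of radius $\delta$ in $\mathcal E$, the map $\Phi$ contracts by a factor $\frac12$ both the norm of $\mathcal E$ and each of the norms
\[
\|U\|_z:=\sup_xe^{-\omega(|x-z|)}|U|_1(x) \,,\qquad z\in\RR^d \,.
\]
Since $\|\Phi(0)\|_{\mathcal E}\leq\delta/2$, the map $\Phi$ preserves this ball and has a unique fixed point $U$ in it. This point is the limit of $\Phi^n(0)$, so it depends measurably on the datum.

We have $\|U\|_{\mathcal E}\leq2C_1\|w\|$. Therefore $\chi U$ and its gradient are bounded by $2C_1(1+\|\nabla\chi\|_\infty)\|w\|\leq\delta$, which is (i). Property (iii) follows from uniqueness, because $\psi$ is radial.

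For (iv), let $\Phi'$ be the map of the second datum. In $\Phi(U')-\Phi'(U')$ the contributions of all points $y\in B(z,r)$ cancel. Hence, by Lemma~\ref{lem:admis}(i),
\begin{align*}
|\Phi(U')-\Phi'(U')|_1(x)&\leq C\int_{|y-z|\geq r}\Psi(x-y)\,d(|w|+|w'|+\mu+\mu')(y)\\
&\leq C\,e^{\omega(|x-z|)-\omega(r)} \,.
\end{align*}
Since $U-U'=(\Phi(U)-\Phi(U'))+(\Phi(U')-\Phi'(U'))$, we get
\[
\|U-U'\|_z\leq\tfrac12\|U-U'\|_z+Ce^{-\omega(r)} \,.
\]
The left side is finite, and (iv) follows.
\end{proof}

\section{Rounding a Density to a Delone Set}

To apply Theorem~\ref{thm:correction} we need Delone sets which satisfy \eqref{eq:datum}. In this section we build them from a net and a flow modulo one.

\subsection{Nets and Flows}

\begin{definition}
An \textbf{$h$-net} is an $h$-separated set $Y\subset\RR^d$ such that every point of $\RR^d$ is at distance less than $h$ from $Y$. Two distinct points of $Y$ are \textbf{adjacent} if their distance is at most $3h$.
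\end{definition}

The closed Voronoi cells of an $h$-net satisfy $B(y,h/2)\subset V_y\subset B(y,h)$, and $V_y$ is determined by $Y\cap B(y,2h)$. We will use three simple facts about the adjacency graph.
\begin{itemize}
\item[(N1)] All degrees are at most $7^d$, by comparing volumes.
\item[(N2)] If $E\subset\RR^d$ is connected, the points $y$ with $V_y\cap E\neq\emptyset$ span a connected subgraph. Indeed, the cells are closed and locally finite, and cells which meet have adjacent centres.
\item[(N3)] Any $y,y'\in Y$ are joined by a path with at most $1+|y-y'|/h$ edges. To see this, subdivide the segment into steps of length at most $h$ and move each point to a nearest point of $Y$.
\end{itemize}

A \textbf{flow} is an antisymmetric function $\phi(y,y')$ on pairs of adjacent points, with values in $\RR$, $\ZZ$ or $\TT$. We set $\partial\phi(y):=\sum_{y'}\phi(y,y')$.

\begin{definition}
Let $m:Y\to\RR$. A \textbf{rounding flow} for $m$ is a flow with values in $[-\frac12,\frac12]$ such that $m(y)-\partial\phi(y)\in\ZZ$ for all $y$.
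\end{definition}

\begin{lemma}\label{lem:flow}
For every $m$ there is a $\TT$-valued flow with $\partial\phi=m \bmod 1$. Hence there is a rounding flow for $m$.
\end{lemma}
\begin{proof}
Let $F\subset Y$ be finite. Sending the mass $m(y)$ from each $y\in F$ along a path to a point outside $F$ solves the equations at the points of $F$. The $\TT$-valued flows form a compact group, so all the equations have a common solution. Finally, lift it antisymmetrically to $[-\frac12,\frac12]$.
\end{proof}

\subsection{The Rounded Set}\label{subsec:rounded}

Fix $N$, depending only on $d$, with $2^{-d-1}N\vol(B_1)\geq7^d+2$, and let $M:=\lceil2N\vol(B_1)\rceil$. Given $\rho\geq N$, set
\[
h:=(N/\rho)^{1/d} \,,\qquad s:=h/(4M) \,.
\]
Let $u$ be a real measurable function with $|u|\leq\rho/2$, and let $Y$ be an $h$-net. Let $\phi$ be a rounding flow for
\begin{equation}\label{eq:mass}
m(y):=\int_{V_y}(\rho+u)\,dx \,.
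\end{equation}
By (N1) and the choice of $N$, the integers $n(y):=m(y)-\partial\phi(y)$ satisfy $2\leq n(y)\leq M$.

Suppose that each $y\in Y$ carries a unit vector $v_y$ and a number $\tau_y\in[\frac14,1]$. The \textbf{cluster} at $y$ consists of the $n(y)$ points
\[
y \,,\qquad y+\tau_ys\,v_y \,,\qquad y+js\,v_y\quad(2\leq j<n(y)) \,.
\]
It lies in $B(y,h/4)$. The \textbf{rounded set} $\Lambda_0$ is the union of the clusters. It is a Delone set, and its only pairs of points at distance less than $s$ are the pairs $\{y,\,y+\tau_ysv_y\}$ with $\tau_y<1$.

\begin{lemma}\label{lem:round}
There is a vector measure $w$ with
\[
\delta_{\Lambda_0}=(\rho+u)\,dx+\dv w \,,\qquad\|w\|\leq C\rho h \,.
\]
The construction commutes with isometries. The restrictions of $\Lambda_0$ and $w$ to $B(z,r)$ depend only on the restrictions of $u,Y,\phi,v,\tau$ to $B(z,r+10h)$.
\end{lemma}
\begin{proof}
For $a,b\in\RR^d$ let $w_{a,b}:=(b-a)\int_0^1\delta_{a+t(b-a)}\,dt$. Then $\dv w_{a,b}=\delta_a-\delta_b$. Set $w:=\sum_{y\in Y}w_y$, where
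\[
w_y:=\sum_{p}w_{p,y}+\int_{V_y}w_{y,x}\,(\rho+u(x))\,dx-\frac12\sum_{y'}\phi(y,y')\,w_{y,y'}
\]
and $p$ runs over the cluster at $y$. The divergences of the three terms, summed over $y$, are
\[
\delta_{\Lambda_0}-\sum_yn(y)\delta_y \,,\qquad\sum_ym(y)\delta_y-(\rho+u)\,dx \,,\qquad-\sum_y\partial\phi(y)\delta_y \,.
\]
They add up to $\delta_{\Lambda_0}-(\rho+u)\,dx$.

Each $w_y$ has total variation at most $Ch$ and is supported within distance $3h$ of $y$. Since $h\le1$, this gives $\|w\|\leq Ch\cdot h^{-d}\le C\rho h$. The remaining claims can be read from the formula for $w_y$.
\end{proof}

Combining this with the previous section we get the following.

\begin{theorem}\label{thm:construction}
There is a constant $C_*$, depending only on $d$ and $\omega$, with the following property. Let $\rho\geq C_*(1+\|u\|_\infty)$, let $\Lambda_0$ be a rounded set as above, and let $Y'\subset Y$ be $1$-separated, possibly empty. Then there is a map $\Theta:\RR^d\to\RR^d$ such that
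\begin{itemize}
\item[(i)] $\Theta-\id$ is bounded by $1$, is $\frac1{10}$-Lipschitz, and vanishes on $B(y,h)$ for all $y\in Y'$;
\item[(ii)] $\Lambda:=\Theta(\Lambda_0)$ is a Delone set, with constants depending only on $d$ and $\rho$;
\item[(iii)] $\widehat{\delta_\Lambda}=\rho\,\delta_0+\widehat u$ on $B_1$.
\end{itemize}
The map $\Theta$ depends measurably on the data, and the construction commutes with isometries.
\end{theorem}
\begin{proof}
Fix a smooth $\chi_0:[0,\infty]\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty]$. Set $\chi(x):=\chi_0(\dist(x,Y')/\sqrt h)$. For $h<\frac1{16}$ this function is smooth, and
\[
\|(1-\chi)\,dx\|\leq Ch^{d/2} \,,\qquad\|\nabla\chi\|_\infty\leq Ch^{-1/2} \,.
\]
By Lemma~\ref{lem:round}, the tuple $(\rho^{-1}\delta_{\Lambda_0},\rho^{-1}u,\rho^{-1}w,\chi)$ is an $\varepsilon$-datum with $\varepsilon=\rho^{-1}\|u\|_\infty+C\sqrt h$. For $C_*$ large we have $\varepsilon\le\varepsilon_0$, and Theorem~\ref{thm:correction} gives $\Theta$ with (i).

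By (i), $\Theta$ is a homeomorphism of $\RR^d$ which multiplies distances by factors between $\frac9{10}$ and $\frac{11}{10}$. This gives (ii), and also $\delta_\Lambda=\Theta_*\delta_{\Lambda_0}$. Hence (iii) follows from Theorem~\ref{thm:correction}(ii).
\end{proof}

\begin{remark}\label{rem:scaling}
If $\Lambda$ satisfies (iii) for the data $R^{-d}\rho$ and $R^{-d}u(\cdot/R)$, then $R^{-1}\Lambda$ satisfies (iii) on $B_R$ for the data $\rho$ and $u$. So we may always assume $R=1$. For general $R$ the condition on the density reads $\rho\geq C_*(R^d+\|u\|_\infty)$.
\end{remark}

\section{Delone Sets with Prescribed Fourier Transform on a Ball}\label{sec:prescribed}

In this section we first describe what the Fourier transform of a Delone set can be on bounded sets. We then prove a version for group actions, and list some consequences.

Call a distribution $T$ \textbf{Hermitian} if $T(-k)=\overline{T(k)}$ in the sense of distributions.

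\begin{theorem}\label{thm:char}
Let $d\geq1$ and let $T$ be a Hermitian distribution on $\RR^d$. Then, the following are equivalent:
\begin{itemize}
\item[(i)] For each $R$ and all large $\rho$ there is a Delone set $\Lambda$ with $\widehat{\delta_\Lambda}=\rho\,\delta_0+T$ on $B_R$.
\item[(ii)] For each $R$ there is a weakly admissible measure $\nu$ with $\widehat\nu=T$ on $B_R$.
\item[(iii)] For each $\theta\in\Cc^\infty(\RR^d)$ the inverse Fourier transform of $\theta T$ is bounded.
\end{itemize}
\end{theorem}
\begin{proof}
$(i)\Rightarrow(ii)$: Take $\nu=\delta_\Lambda-\rho\,dx$ and use Theorem~\ref{thm:Str}.

$(ii)\Rightarrow(iii)$: If $\theta$ is supported in $B_R$, the function in question is the convolution of $\nu$ with a Schwartz function. It is bounded because $\nu$ is translation bounded, by Theorem~\ref{thm:Str}.

$(iii)\Rightarrow(i)$: Take $\theta$ real, even and equal to $1$ on $B_R$. The inverse Fourier transform $u$ of $\theta T$ is real and bounded. Apply Theorem~\ref{thm:construction} and Remark~\ref{rem:scaling}, with any net and a flow from Lemma~\ref{lem:flow}.
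\end{proof}

Now let $\RR^d$ act freely, in a Borel way, on a standard Borel space $X$. For a Borel set $D\subset X$ and $\xi\in X$ write $Y_\xi(D):=\{t\in\RR^d:t\cdot\xi\in D\}$. We need two standard facts.
\begin{itemize}
\item[(B1)] For each $h>0$ there is a Borel set $D$ such that every $Y_\xi(D)$ is an $h$-net (\cite{Kec} and \cite[Sect.~2]{Slu}).
\item[(B2)] A Borel graph of bounded degree has a Borel maximal independent set \cite[Sect.~4]{KST}. Hence, for $D$ as in (B1) and $r>0$, each Borel $D'\subset D$ has a Borel subset $D''$ such that every $Y_\xi(D'')$ is a maximal $r$-separated subset of $Y_\xi(D')$.
\end{itemize}
A family of objects indexed by $\xi$ is \textbf{equivariant} if the object at $t\cdot\xi$ is the translate by $-t$ of the object at $\xi$.

\begin{lemma}\label{lem:equivflow}
Let $d\geq2$, let $\PP$ be an invariant probability measure on $X$, and let $D$ be as in (B1). Let $m_\xi:Y_\xi(D)\to\RR$ be Borel and equivariant. Then, on an invariant set of full measure, there is a Borel equivariant rounding flow for $m_\xi$.
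\end{lemma}
\begin{proof}
We drop $\xi$ from the notation. By (B2) there are equivariant sets $Y=Y_0\supset Y_1\supset\cdots$ such that $Y_{j+1}$ is a maximal $2^{j+1}h$-separated subset of $Y_j$. For $y\in Y_j$ let $p_j(y)$ be a nearest point of $Y_{j+1}$, and join $y$ to $p_j(y)$ by a shortest path in $Y$. Ties are broken by the lexicographic order, which is translation invariant. By (N3), each path has at most $C2^j$ vertices.

Set $m_0:=m$. Let $\phi_j$ be the flow which sends $m_j(y)$ along the path from $y$, for all $y\in Y_j$, and let
\[
m_{j+1}(z):=\sum_{p_j(y)=z}m_j(y) \,.
\]
Then $m_j$ is supported on $Y_j$ and $\partial\phi_j=m_j-m_{j+1}$.

Let $E_j\supset Y_j$ be the set of vertices on the paths of stage $j$. For $L\geq2^jh$, the ball $B_L$ meets at most $C(2^{-j}L/h)^d$ of these paths. By invariance of $\PP$, the expected number of points of $E_j$ per unit volume is therefore at most $Ch^{-d}2^{-j(d-1)}$. Since $d\geq2$, this is summable in $j$. So almost surely each bounded set meets only finitely many $E_j$.

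On this invariant event the sum $\phi:=\sum_j\phi_j$ is finite on each edge, and $\partial\phi=m$. Subtract from each value of $\phi$ the nearest integer, rounding half-integers towards zero. The result is a rounding flow.
\end{proof}

\begin{theorem}\label{thm:actions}
Let $d\geq2$, and let $\RR^d$ act freely on a standard probability space $(X,\PP)$, preserving $\PP$. Let $u$ be a bounded real Borel function on $X$, and put $u_\xi(t):=u(t\cdot\xi)$. Let $R>0$ and $\rho\geq C_*(R^d+\|u\|_\infty)$. Then there is a Borel equivariant map $\xi\mapsto\Lambda_\xi$, defined on an invariant set of full measure, such that
\begin{itemize}
\item[(i)] $\Lambda_\xi$ is a Delone set with constants independent of $\xi$;
\item[(ii)] $\widehat{\delta_{\Lambda_\xi}}=\rho\,\delta_0+\widehat{u_\xi}$ on $B_R$;
\item[(iii)] the map is injective.
\end{itemize}
In particular, taking $u=0$, the action is isomorphic to a stealthy Delone process with density $\rho$ and gap $B_R$.
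\end{theorem}
\begin{proof}
After rescaling the action we may assume $R=1$. Take an equivariant $h$-net $Y_\xi$ from (B1), a maximal $1$-separated subset $Y'_\xi$ from (B2), and a rounding flow for the masses \eqref{eq:mass} of $u_\xi$ from Lemma~\ref{lem:equivflow}. Let every $v_y$ be the first coordinate vector.

Fix a Borel injection $\ell:X\to[\frac14,\frac13]$. Set $\tau_y:=\ell(y\cdot\xi)$ for $y\in Y'_\xi$, and $\tau_y:=1$ otherwise. Theorem~\ref{thm:construction} gives $\Lambda_\xi$ with (i) and (ii).

The clusters at points of $Y'_\xi$ are not moved by $\Theta$. All pairs which were at distance at least $s$ remain at distance at least $\frac9{10}s$. So the pairs in $\Lambda_\xi$ at distance at most $s/3$ are exactly
\[
\{y,\ y+\ell(y\cdot\xi)\,s\,v_y\} \,,\qquad y\in Y'_\xi \,.
\]
Any one of them determines $y$ and $y\cdot\xi$, and hence $\xi$. This proves (iii). An injective Borel map between standard Borel spaces is a Borel isomorphism onto its image, which gives the last claim.
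\end{proof}

If $u$ has mean zero, (ii) shows that the process has density $\rho$, and that on $B_R$ its Bartlett spectrum is the spectral measure of $u$. We give two applications to the inverse problem of diffraction.

\begin{corollary}
Let $d\geq2$, $R>0$, and let $g\in L^1(\RR^d)$ be real. For all large $\rho$ there is a Delone process of density $\rho$, isomorphic as an action to the Poisson process, whose structure factor on $B_R$ is $|\widehat g|^2$.
\end{corollary}
\begin{proof}
The translation action on a Poisson process $\Pi$ is free on an invariant set of full measure. Let $\zeta(x)$ be the indicator of $\dist(x,\Pi)<a$, minus its mean. Its covariance $c$ is continuous, non-negative and supported in $\overline{B_{2a}}$. For $a$ small, $\widehat c$ is smooth and positive on $B_{R+1}$. Choose a real Schwartz function $g_1$ with $\widehat{g_1}=\widehat c^{\,-1/2}$ on $B_R$.

The field $u:=\sqrt\rho\;g*g_1*\zeta$ has spectral density $\rho|\widehat g|^2$ on $B_R$, and $\|u\|_\infty=O(\sqrt\rho)$. So Theorem~\ref{thm:actions} applies for large $\rho$.
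\end{proof}

For example, the structure factor on $B_R$ can be $0$, or exactly $|k|^\alpha$ for any $\alpha>0$.

\begin{corollary}
Let $d\geq2$, $R>0$, and let $\sum_kc_k\delta_k$ be a weakly admissible pure point measure with $c_0=0$ and $c_{-k}=\overline{c_k}$. For all large $\rho$ there is an ergodic Delone process with pure point diffraction, whose diffraction on $B_R$ is $\rho^2\delta_0+\sum_k|c_k|^2\delta_k$.
\end{corollary}
\begin{proof}
Let $\Gamma$ be a countable dense subgroup of $\RR^d$ which contains all $k$ with $c_k\neq0$, and let $X$ be the compact dual of the discrete group $\Gamma$. The natural action of $\RR^d$ on $X$ is free and ergodic, with pure point spectrum. Apply Theorem~\ref{thm:actions} to $u(\xi):=\sum_{|k|<R}c_k\,\xi(k)$, which converges absolutely.
\end{proof}

\section{Isotropic Stealthy Processes with Fast Decay of Correlations}

In this section we prove the main result of the paper. The flow of Lemma~\ref{lem:equivflow} depends on the net over long distances, so it gives no good bound on correlations. We replace it by a uniformly random flow.

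\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $\omega$ be a weight. There is a constant $C(d,\omega)$ such that, for all $R>0$ and $\rho\geq C(d,\omega)R^d$, there is a Delone process $\Lambda$ of density $\rho$ with the following properties.
\begin{itemize}
\item[(i)] The law of $\Lambda$ is invariant under all isometries of $\RR^d$.
\item[(ii)] $\Lambda$ is stealthy, with gap $B_R$.
\item[(iii)] For all local polynomials $F_1,\dots,F_n$ there is a constant $A$ such that
\[
\Bigl|\,\EE\prod_{i=1}^nF_i(\Lambda-x_i)-\prod_{i=1}^n\EE F_i(\Lambda)\Bigr|\leq A\,e^{-\omega(Rt)} \,,\qquad t:=\min_{i\neq j}|x_i-x_j| \,.
\]
\item[(iv)] $\Lambda$ is mixing of all orders. Its diffraction is $\rho^2\delta_0+\rho\,S(k)\,dk$, where $S$ is radial, of class $C^\infty$, and zero on $B_R$.
\end{itemize}
\end{theorem}

We first construct the net and the flow. In this section $\rho$ and $h=(N/\rho)^{1/d}$ are fixed, and constants may depend on them.

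\subsection{The Random Net}

Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes of intensity $h^{-d}$. Each of their points carries an independent, uniformly distributed orthonormal frame. Call $x\in\Pi_j$ \textbf{active} if no other point of $\Pi_j$ lies within distance $8h$ of it.

We define $h$-separated sets $\emptyset=Y^0\subset Y^1\subset\cdots$. To pass from $Y^{j-1}$ to $Y^j$, each active $x\in\Pi_j$ does the following. It considers the compact set of points of $\overline{B(x,3h)}$ which are at distance at least $h$ from $Y^{j-1}$ and from the points it has already added. While this set is non-empty, it adds its lexicographically first point $y$, with respect to the frame of $x$, and marks $y$ with the first vector $v_y$ of that frame.

This stops after boundedly many steps. Points added by different active points of $\Pi_j$ are more than $2h$ apart, so $Y^j$ is $h$-separated. Let $Y:=\bigcup_jY^j$, with its marks. Its law is invariant under all isometries.

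\begin{lemma}\label{lem:net}
Almost surely $Y$ is an $h$-net. Moreover, there is $c>0$ such that for all $z,r,j$:
\begin{itemize}
\item[(i)] $Y^j\cap B(z,r)$, with its marks, depends only on the restrictions of $\Pi_1,\dots,\Pi_j$ to $B(z,r+11hj)$.
\item[(ii)] $\PP\bigl(Y\cap B(z,r)\neq Y^j\cap B(z,r)\bigr)\leq C(1+r)^de^{-cj}$.
\end{itemize}
\end{lemma}
\begin{proof}
A point added in $B(z,r)$ at stage $j$ comes from some $x\in B(z,r+3h)$. Whether $x$ is active depends on $\Pi_j$ within distance $8h$ of $x$. What it adds depends on its frame and on $Y^{j-1}$ within distance $4h$ of $x$. So (i) follows by induction.

Suppose that $\Pi_j$ has an active point in $B(z,2h)$. Then every point of $B(z,h)$ is at distance less than $h$ from $Y^j$, and so no point is ever added to this ball again. These events are independent in $j$ and have the same positive probability. Covering $B(z,r)$ by balls of radius $h$ gives (ii), and also shows that $Y$ is a net.
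\end{proof}

\subsection{The Random Flow}

Let $m(y):=\rho\vol(V_y)$. By Lemma~\ref{lem:flow}, the $\TT$-valued flows with $\partial\phi=m\bmod1$ form a coset of the compact group $\ker\partial$. Given the marked net, let $\phi$ be distributed according to Haar measure on this coset.

The characters of the group of all $\TT$-valued flows are $\phi\mapsto\ee(\langle a,\phi\rangle)$. Here $a$ is a finitely supported integer flow, and $\langle a,\phi\rangle=\sum a(y,y')\phi(y,y')$ is a sum over unordered edges. For a finitely supported $g:Y\to\ZZ$ set $dg(y,y'):=g(y)-g(y')$. Then $\langle dg,\phi\rangle=\sum_yg(y)\,\partial\phi(y)$, so $d$ is the dual homomorphism of $\partial$. By Pontryagin duality, the annihilator of $\ker\partial$ is the image of $d$. Therefore
\begin{equation}\label{eq:char}
\EE\bigl[\ee(\langle a,\phi\rangle)\mid Y\bigr]=
\begin{cases}
\ee\bigl(\sum_yg(y)m(y)\bigr)&\text{if $a=dg$, with $g$ finitely supported,}\\
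0&\text{if there is no such $g$.}
\end{cases}
\end{equation}
This formula also shows that the conditional law of $\phi$ is measurable in $Y$ and commutes with isometries.

At least two edges leave any finite non-empty set $F\subset Y$. Indeed, let $y\in F$ have maximal first coordinate. The points of $Y$ nearest to $y+h(1,\pm\sqrt3,0,\dots,0)$ are distinct, adjacent to $y$, and outside $F$. Taking $F=\{g\neq0\}$, we see that a non-zero $dg$ is never supported on one edge. By \eqref{eq:char}, each $\phi(y,y')$ is uniform on $\TT$. So almost surely $\phi$ has a unique lift to $(-\frac12,\frac12)$, and this lift is a rounding flow.

For a closed ball $K$, let $K^{+q}$ be the concentric closed ball whose radius is larger by $qh$. Let $\phi|_K$ be the restriction of $\phi$ to the edges with both ends in $K$.

\begin{lemma}\label{lem:findep}
Let $K_1,\dots,K_n$ be closed balls such that the $K_i^{+5}$ are pairwise disjoint. Given the marked net, the flows $\phi|_{K_i}$ are independent, and the law of $\phi|_{K_i}$ depends only on $Y\cap K_i^{+5}$.
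\end{lemma}
\begin{proof}
Let $a_i$ be an integer flow supported on the edges inside $K_i$, and let $a:=\sum_ia_i$. Suppose that $a=dg$ with $g$ finitely supported.

Since $d\geq2$, the set $E:=\RR^d\setminus\bigcup_iK_i^{+2}$ is connected. By (N2), the points whose cells meet $E$ span an infinite connected subgraph. None of them lies in any $K_i$, so $dg$ vanishes on this subgraph. Hence $g$ is constant on it, and the constant is $0$. In particular $g$ vanishes on $Y\cap E$.

Thus $g=\sum_ig_i$, with $g_i$ supported in $K_i^{+2}$. The flows $dg_i$ are supported on edges inside the disjoint balls $K_i^{+5}$, and therefore $dg_i=a_i$.

This shows that $a$ is in the image of $d$ if and only if every $a_i$ is. By \eqref{eq:char},
\[
\EE\bigl[\ee(\langle a,\phi\rangle)\mid Y\bigr]=\prod_{i=1}^n\EE\bigl[\ee(\langle a_i,\phi\rangle)\mid Y\bigr] \,,
\]
which is the independence. Finally, the equation $a_i=dg_i$ for $g_i$ supported in $K_i^{+2}$, and the masses $m(y)$ for $y\in K_i^{+2}$, involve only $Y\cap K_i^{+5}$.
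\end{proof}

Write $\Xi$ for the marked net together with the flow, and $\Xi|_K$ for its restriction to $K$.

\begin{lemma}\label{lem:mix}
There is $c>0$ with the following property. Let $r\geq10h$, and let $K_1,\dots,K_n$ be closed balls of radius $r$ whose centres are at mutual distances at least $5r$. If $H_i$ is a function of $\Xi|_{K_i}$ with $|H_i|\leq1$, then
\[
\Bigl|\,\EE\prod_iH_i-\prod_i\EE H_i\Bigr|\leq Cn\,e^{-cr} \,.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:findep}, the conditional expectation of $\prod_iH_i$ given the marked net is $\prod_iG_i(Y\cap K_i^{+5})$. Here $G_i(Y\cap K_i^{+5})$ is the conditional expectation of $H_i$. We regard $G_i$ as a measurable function of finite marked sets, with $|G_i|\leq1$.

Let $j:=\lfloor r/(22h)\rfloor$. By Lemma~\ref{lem:net}(i), the variables $G_i(Y^j\cap K_i^{+5})$ depend on the Poisson processes in disjoint balls, and so they are independent. By Lemma~\ref{lem:net}(ii), each of them differs from $G_i(Y\cap K_i^{+5})$ with probability at most $Ce^{-cr}$, for a suitable $c>0$.
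\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Remark~\ref{rem:scaling} we may assume $R=1$. We use Theorems~\ref{thm:correction} and~\ref{thm:construction} with the weight $5\omega$, and we take $\rho\geq C_*$ so large that $10h\leq1$.

Let $\Lambda_0$ be the rounded set built from $\Xi$, with $u=0$ and all $\tau_y=1$. Let $\Lambda=\Theta(\Lambda_0)$ be given by Theorem~\ref{thm:construction} with $Y'=\emptyset$, so that $\Theta=\id+U$. Then $\Lambda$ is a Delone process. The law of $\Xi$ is invariant under isometries, which gives (i). Theorem~\ref{thm:construction}(iii) gives (ii), and shows that the density is $\rho$.

(iii) Suppose that the test functions in $F_1,\dots,F_n$ are supported in $B_{r_0}$. The $F_i$ are bounded, so we may assume that $r:=t/5$ is larger than $r_0+2$. Let $K_i$ be the closed ball of radius $r$ around $x_i$. In this paragraph and the next, $A$ denotes constants independent of $x_1,\dots,x_n$.

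Consider two realizations $\Xi,\Xi'$ which agree on $K_i$. By Lemma~\ref{lem:round}, the corresponding data agree on $B(x_i,r-1)$. By Theorem~\ref{thm:correction}(iv) and subadditivity,
\[
|U-U'|\leq A\,e^{-5\omega(r-1)}\leq A\,e^{-\omega(t)}\qquad\text{on }B(x_i,r_0+1) \,.
\]
Since $|U|\leq1$, the variable $F_i(\Lambda-x_i)$ involves only the boundedly many points $p+U(p)$ with $p\in\Lambda_0\cap B(x_i,r_0+1)$, and it is a Lipschitz function of them. So its values for $\Xi$ and $\Xi'$ differ by at most $Ae^{-\omega(t)}$. It follows that
\[
H_i:=\EE\bigl[F_i(\Lambda-x_i)\bigm|\Xi|_{K_i}\bigr]
\quad\text{satisfies}\quad
|F_i(\Lambda-x_i)-H_i|\leq A\,e^{-\omega(t)}
\]
almost surely. Lemma~\ref{lem:mix} now bounds the left side of (iii) by $A(e^{-\omega(t)}+e^{-ct/5})$. Since $\omega(t)=o(t)$, this proves (iii).

(iv) A bounded measurable function can be approximated in $L^2$ by local polynomials, and by the Weierstrass theorem the approximants can be taken uniformly bounded. So (iii) implies that \eqref{eq:defect} tends to $0$.

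Let $f\in\Cc^\infty(\RR^d)$. By (iii), the covariance of $\delta_\Lambda(f)$ and $\delta_{\Lambda-x}(f)$ decays faster than any power of $|x|$. Up to reflection it is the Fourier transform of $|\widehat f|^2\sigma$, so this measure has a smooth density. For each $k$ we can choose $f$ with $\widehat f(k)\neq0$. Hence $\sigma$ has a smooth density, which is radial by (i) and vanishes on $B_R$ by (ii).
\end{proof}

\section{On the Sharpness of the Hypotheses}

We complete the paper by showing that the restrictions on the dimension, the density and the weight in Theorem~\ref{thm:main} are needed. The arguments are standard, and the first is that of \cite{AGL}.

\begin{theorem}
Let $\Lambda$ be a stealthy Delone process on $\RR^d$, with density $\rho$ and gap $B_R$. Then
\begin{itemize}
\item[(i)] If $d=1$, the process has the eigenvalue $\rho$. In particular it is not weakly mixing.
\item[(ii)] $\rho\geq c_dR^d$, where $c_d>0$ depends only on $d$.
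\item[(iii)] Let $\omega$ be increasing, with $\omega(t)/\log t\to\infty$, and suppose that \eqref{eq:logint} fails. Then there is a real $f\in\Cc^\infty(\RR^d)$ such that
\[
c_f(x):=\Cov\bigl(\delta_\Lambda(f),\delta_{\Lambda-x}(f)\bigr)
\]
is not $O(e^{-\omega(|x|)})$.
\end{itemize}
\end{theorem}
\begin{proof}
Fix a Schwartz function $\beta\geq0$ with $\int\beta=1$, $\beta(0)>0$ and $\widehat\beta$ supported in $B_1$. Let $\beta_R(x):=R^d\beta(Rx)$. Almost surely $\beta_R*\delta_\Lambda=\rho$ everywhere.

(i) The function $H(x):=1_{[0,\infty)}(x)-\int_{-\infty}^x\beta_R$ is bounded and decays rapidly. For $x>0$, the function $F:=H*\delta_\Lambda$ satisfies
\[
F(x)-F(0)=\#\bigl(\Lambda\cap(0,x]\bigr)-\rho x \,.
\]
So $Z(\Lambda):=\ee(-F(0))$ satisfies $Z(\Lambda-x)=\ee(\rho x)Z(\Lambda)$.

(ii) Evaluating $\beta_R*\delta_\Lambda$ at a point of $\Lambda$ gives $\rho\geq R^d\beta(0)$.

(iii) Suppose that $c_f(x)=O(e^{-\omega(|x|)})$. The Fourier transform of $c_f$ is continuous, it is the density of $|\widehat f|^2\sigma$, and it vanishes on $B_R$. For a unit vector $\theta$, let $\nu_\theta$ be the image of $c_f\,dx$ under $x\mapsto\theta\cdot x$. Then $\widehat{\nu_\theta}$ vanishes on $(-R,R)$, and
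\[
|\nu_\theta|\bigl([t,\infty)\bigr)=O\bigl(e^{-\omega(t)/2}\bigr) \,.
\]
By Levinson's theorem \cite[Ch.~VII.A]{Koo}, a finite measure $\nu$ on $\RR$ is zero if $\widehat\nu$ vanishes on an interval and $\int_1^\infty t^{-2}\log|\nu|([t,\infty))\,dt=-\infty$. Hence $\nu_\theta=0$ for all $\theta$, and so $c_f=0$.

If this held for all real $f\in\Cc^\infty(\RR^d)$, we would have $\delta_\Lambda=\rho\,dx$ almost surely, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGL} M. Aizenman, S. Goldstein, J. L. Lebowitz, \emph{Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems}, J. Stat. Phys. \textbf{103} (2001), 601--618.

\bibitem{AKKV} L. Alon, M. Kummer, P. Kurasov, C. Vinzant, \emph{Higher dimensional Fourier quasicrystals from Lee--Yang varieties}, Invent. Math. \textbf{239} (2025), 321--376.

\bibitem{TAO} M. Baake, U. Grimm, \emph{Aperiodic Order. Vol.~1: A Mathematical Invitation}, Cambridge University Press, 2013.

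\bibitem{Bj1} M. Bj\"orklund, \emph{Hyperuniform Delone realizations and rigidity}, preprint.

\bibitem{Bj2} M. Bj\"orklund, \emph{Stealthy point processes and lattice induction}, preprint.

\bibitem{BRV} A. Bondarenko, D. Radchenko, M. Viazovska, \emph{Optimal asymptotic bounds for spherical designs}, Ann. of Math. \textbf{178} (2013), 443--452.

\bibitem{FTS} M. Florescu, S. Torquato, P. J. Steinhardt, \emph{Designer disordered materials with large, complete photonic band gaps}, Proc. Natl. Acad. Sci. USA \textbf{106} (2009), 20658--20663.

\bibitem{GJT} A. Gabrielli, M. Joyce, S. Torquato, \emph{Tilings of space and superhomogeneous point processes}, Phys. Rev. E \textbf{77} (2008), 031125.

\bibitem{GL} S. Ghosh, J. L. Lebowitz, \emph{Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture}, Comm. Math. Phys. \textbf{363} (2018), 97--110.

\bibitem{Ing} A. E. Ingham, \emph{A note on Fourier transforms}, J. London Math. Soc. \textbf{9} (1934), 29--32.

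\bibitem{Kar} P. P. Kargaev, \emph{The Fourier transform of the characteristic function of a set, vanishing on an interval}, Mat. Sb. \textbf{117} (1982), 397--411.

\bibitem{Kec} A. S. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 283--295.

\bibitem{KST} A. S. Kechris, S. Solecki, S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem{KL} M. N. Kolountzakis, N. Lev, \emph{On non-periodic tilings of the real line by a function}, Int. Math. Res. Not. (2016), 4588--4601.

\bibitem{Koo} P. Koosis, \emph{The Logarithmic Integral I}, Cambridge University Press, 1988.

\bibitem{KS} P. Kurasov, P. Sarnak, \emph{Stable polynomials and crystalline measures}, J. Math. Phys. \textbf{61} (2020), 083501.

\bibitem{LR} R. Lachi\`eze-Rey, \emph{Maximal rigidity of random measure and uniqueness pairs: stealthy processes, quasicrystals and periodicity}, preprint.

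\bibitem{Lac} M. Laczkovich, \emph{Uniformly spread discrete sets in $\RR^d$}, J. London Math. Soc. \textbf{46} (1992), 39--57.

\bibitem{LK} L. Lotz, M. A. Klatt, \emph{Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity}, preprint.

\bibitem{MU} A. S. Marks, S. T. Unger, \emph{Borel circle squaring}, Ann. of Math. \textbf{186} (2017), 581--605.

\bibitem{Slu} K. Slutsky, \emph{Lebesgue orbit equivalence of multidimensional Borel flows: a picturebook of tilings}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 1966--1996.

\bibitem{Str} N. Strungaru, \emph{On the Fourier transformability of strongly almost periodic measures}, arXiv preprint, April 2017.

\bibitem{Tor} S. Torquato, \emph{Hyperuniform states of matter}, Phys. Rep. \textbf{745} (2018), 1--95.

\bibitem{TZS} S. Torquato, G. Zhang, F. H. Stillinger, \emph{Ensemble theory for stealthy hyperuniform disordered ground states}, Phys. Rev. X \textbf{5} (2015), 021020.

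\bibitem{UST} O. U. Uche, F. H. Stillinger, S. Torquato, \emph{Constraints on collective density variables: two dimensions}, Phys. Rev. E \textbf{70} (2004), 046122.

\end{thebibliography}

\end{document}
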